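\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The Ising mass in a small field]{The mass of the high-dimensional Ising model for magnetic fields tending to zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{2020 Mathematics Subject Classification.} 60K35, 82B20, 82B27, 82B41.}
\thanks{\textit{Key words:}\quad Correlation length, critical exponent, Ising model, Lyapunov exponent, magnetic field, random walk.}

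\begin{abstract}
The mass of the nearest-neighbor Ising model on $\Z^d$ in a field $h>0$ is the exponential decay rate of its truncated two-point function. We show that at the critical temperature the mass is of order $h^{1/3}$ if $d\ge5$ and equals $h^{1/3+o(1)}$ if $d=4$, as mean field theory predicts. The classical lower bound of Penrose and Lebowitz is linear in $h$. For $d\ge5$ we also obtain two-sided pointwise bounds on the two-point function, uniformly over the crossover between the critical isotherm and the high-temperature phase. The proof compares the model with a random walk killed by a small constant potential.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction, results, and examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $d\ge2$, $\be>0$ and $h\ge0$. The Ising model on a finite set $\La\subset\Z^d$ gives to $\si\in\{-1,1\}^\La$ a probability proportional to
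\[
\exp\Big(\be\sum_{xy}\si_x\si_y+h\sum_{x\in\La}\si_x\Big),
\]
where the first sum runs over the nearest-neighbor edges of $\La$. By Griffiths' inequalities the expectations $\av{\cdot}_\La$ converge as $\La\nearrow\Z^d$ to a translation invariant state $\av{\cdot}_{\be,h}$. Its magnetization, truncated two-point function and susceptibility are
\[
M(\be,h):=\av{\si_0}_{\be,h},\qquad G_{\be,h}(x):=\av{\si_0\si_x}_{\be,h}-M(\be,h)^2,
\]
and $\chi(\be,h):=\sum_xG_{\be,h}(x)$. The subject of this paper is the \emph{mass}, or inverse correlation length,
\begin{equation}\label{mass}
m(\be,h):=\lim_{n\to\infty}\frac{-\ln G_{\be,h}(ne_1)}{n}.
\end{equation}
We write $\be_c$ for the critical inverse temperature and $|x|$ for the maximum norm. The letters $c$ and $C$ denote positive finite constants which may change from line to line. They depend only on $d$ and, where it occurs, on the parameter $K$.

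The next proposition collects standard facts. References and short proofs are given in the appendix.

\begin{pro}\label{std}
Assume that $h>0$, or that $h=0$ and $\be<\be_c$.

{\rm(a)} $G_{\be,h}(x)$ is non-negative and non-increasing in $h$. The magnetization is non-decreasing in $\be$ and $h$. It is concave in $h$, with derivative $\chi$. For $0<\be'\le\be$,
\begin{equation}\label{extra}
M(\be,h)\le M\big(\be',\,h+2d(\be-\be')M(\be,h)\big).
\end{equation}

{\rm(b)} The sequence $(G_{\be,h}(ne_1))_{n\ge0}$ is non-increasing and log-convex. In particular, the limit {\rm(\ref{mass})} exists and $G_{\be,h}(ne_1)\le e^{-m(\be,h)n}$. Moreover,
\begin{equation}\label{mms}
G_{\be,h}(\|x\|_1e_1)\le G_{\be,h}(x)\le G_{\be,h}(|x|e_1).
\end{equation}

{\rm(c)} If $d\ge3$ then for all $x\ne0$,
\begin{equation}\label{ir}
G_{\be,h}(x)\le C\be^{-1}|x|^{2-d}\,e^{-m(\be,h)|x|/2}.
\end{equation}
\end{pro}

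For $d\ge4$ the critical exponents are expected to take their mean field values. This is known for the exponent $\delta=3$ of the magnetization on the critical isotherm $\be=\be_c$, and for the exponent $\nu=1/2$ of the mass in zero field. We shall use both results.

\begin{pro}{\rm(\cite{ABF87,AF86} and \cite{Ai82,DP25})}\label{known}
If $d\ge5$ then
\begin{eqnarray}
\label{delta} c\,h^{1/3}\ \le\ M(\be_c,h)&\le& C\,h^{1/3}\qquad\qquad(0<h\le1),\\
\label{nu} m(\be,0)&\ge& c\,(\be_c-\be)^{1/2}\qquad(\be_c/2\le\be<\be_c).
\end{eqnarray}
If $d=4$ then $M(\be_c,h)=h^{1/3+o(1)}$ as $h\searrow0$, and $m(\be,0)=(\be_c-\be)^{1/2+o(1)}$ as $\be\nearrow\be_c$.
\end{pro}

For the mass on the critical isotherm the prediction is $m(\be_c,h)\approx h^{\nu_c}$ with $\nu_c=1/3$. An upper bound of this order follows quickly from (\ref{ir}) and (\ref{delta}). The problem is the lower bound. In zero field such bounds rest on the Simon--Lieb inequality, and we know of no version of it which involves only truncated correlations. In a field, the Lee--Yang theorem gives the following.

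\begin{theo}{\rm(\cite{PL74}, see also \cite{FR17})}\label{pl}
For every $\be>0$,
\[
\liminf_{h\searrow0}\frac{m(\be,h)}{h}>0.
\]
\end{theo}

Ott \cite{Ot20} determined the precise asymptotics of $G_{\be,h}(x)$ for fixed $h>0$. For $d=2$, Camia, Jiang and Newman \cite{CJN20} proved that $m(\be_c,h)$ is of order $h^{8/15}$. A second proof is given in \cite{KR22}. Both proofs use planar crossing estimates. For $d\ge3$ we are not aware of an earlier determination of $\nu_c$. Our first result provides it for all $d\ge4$.

\begin{theorem}\label{iso}
If $d\ge5$ then for all sufficiently small $h>0$,
\[
c\,h^{1/3}\le m(\be_c,h)\le C\,h^{1/3}.
\]
If $d=4$ then $m(\be_c,h)=h^{1/3+o(1)}$ as $h\searrow0$.
\end{theorem}

The lower bound comes from an inequality which holds in every dimension and trades the field for an increase in temperature. For $h>0$ set
\begin{equation}\label{kappa}
\ka=\ka(\be,h):=\ln\Big(1+\frac{h}{2d\be M(\be,h)}\Big).
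\end{equation}

\begin{theorem}\label{comp}
Let $d\ge2$, $h>0$ and $0<\be'\le\be$ with $\be'<\be_c$. Then for all $U\subset\Z^d$ and all real $N\ge0$,
\begin{equation}\label{split}
\sum_{x\in U}G_{\be,h}(x)\le\Big(\frac{\be}{\be'}\Big)^N\sum_{x\in U}G_{\be',0}(x)+\frac{M(\be,h)}{h}\,e^{-\ka N}.
\end{equation}
In particular,
\begin{equation}\label{mm}
m(\be,h)\ge\frac{\ka}{\ka+\ln(\be/\be')}\ m(\be',0).
\end{equation}
\end{theorem}

For $d\ge5$ this controls the two-point function at all distances, and not only on the critical isotherm. The relevant length scale is
\[
\xi=\xi(\be,h):=\big(|\be-\be_c|+h^{2/3}\big)^{-1/2}.
\]
We call $(\be,h)$ \emph{near-critical} if $h>0$ and $\xi$ exceeds a sufficiently large constant which depends only on $d$.

\begin{theorem}\label{upp}
Let $d\ge5$ and $K\ge1$. For all near-critical $(\be,h)$ with $\be\le\be_c+Kh^{2/3}$ and all $x\ne0$,
\[
G_{\be,h}(x)\le C\,|x|^{2-d}\,e^{-c|x|/\xi}.
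\]
\end{theorem}

\begin{theorem}\label{low}
Let $d\ge5$. For all near-critical $(\be,h)$ and all $x\ne0$,
\[
G_{\be,h}(x)\ge c\,|x|^{2-d}\,e^{-C|x|/\xi}.
\]
\end{theorem}

Together these bounds give our main result. Its special case $\be=\be_c$ is Theorem \ref{iso} for $d\ge5$.

\begin{theorem}\label{main}
Let $d\ge5$ and $K\ge1$. For all near-critical $(\be,h)$ with $\be\le\be_c+Kh^{2/3}$,
\[
c\,\big(|\be-\be_c|^{1/2}+h^{1/3}\big)\le m(\be,h)\le C\,\big(|\be-\be_c|^{1/2}+h^{1/3}\big).
\]
\end{theorem}

\begin{ex}\label{ex1}
For $\be=\be_c$ and $\be'=\be_ce^{-\ka}$, inequality (\ref{mm}) reads
\begin{equation}\label{half}
m(\be_c,h)\ge\tfrac12\,m(\be_ce^{-\ka},0).
\end{equation}
Hence, in any dimension in which the three exponents exist,
\begin{equation}\label{expo}
\nu_c\le\nu\,(1-1/\delta).
\end{equation}
The mean field values satisfy (\ref{expo}) with equality.
\end{ex}

\begin{ex}\label{ex2}
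Near-critical scaling limits in high dimensions are expected to be massive in the bulk; see the discussion in \cite{CJN21}. We confirm this for subsequential limits. Let $d\ge5$, $\be=\be_c$ and $h=L^{-3}$, so that $\xi=L$. For continuous $f:\R^d\to[-1,1]$ with compact support set
\[
\Phi_L(f):=L^{-(d+2)/2}\sum_xf(x/L)\,\big(\si_x-M(\be_c,h)\big).
\]
By Theorems \ref{upp} and \ref{low}, every sequence $L\to\infty$ has a subsequence along which the measures $L^{-2}\sum_xG_{\be_c,h}(x)\delta_{x/L}$ converge weakly. The limit has a density $\mathcal G$ with
\[
c\,|x|^{2-d}e^{-C|x|}\le\mathcal G(x)\le C\,|x|^{2-d}e^{-c|x|}.
\]
Along this subsequence the finite-dimensional distributions of $\Phi_L$ converge to those of the centered Gaussian field with covariance kernel $\mathcal G$.

Only the vanishing of the cumulants of order $k\ge3$ needs proof. In a finite volume apply the fields $h+zf(x/L)$, where $z$ is complex and $|z|<h$. By the Lee--Yang theorem \cite{LY52}, $\av{\si_y}_\La$ is analytic in $z$ and has positive real part. By Carath\'eodory's inequality its $j$-th Taylor coefficient has modulus at most $2M(\be_c,h)h^{-j}$. The $k$-th cumulant of $\sum_yf(y/L)\si_y$ is the $(k-1)$-st derivative of $\sum_yf(y/L)\av{\si_y}_\La$ at $z=0$. Therefore, by (\ref{delta}), the $k$-th cumulant of $\Phi_L(f)$ is
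\[
O\big(L^{-(d+2)k/2}\,L^{d}\,L^{-1}\,L^{3(k-1)}\big)=O\big(L^{-(d-4)(k-2)/2}\big).
\]
\end{ex}

The last two examples show what the method does not give.

\begin{ex}\label{ex3}
Theorem \ref{comp} need not be sharp in low dimensions. For $d=2$ one has $\nu=1$ and $\delta=15$, so (\ref{expo}) gives $\nu_c\le14/15$ instead of $8/15$.

For $d=3$ we obtain only a qualitative improvement of Theorem \ref{pl}. Let $\be'\searrow0$ in (\ref{mm}) and use the high-temperature bound $m(\be',0)\ge-\ln(2d\be')$. This yields $m(\be,h)\ge\ka$. Since $M(\be_c,h)\to0$ as $h\searrow0$ by \cite{ADS15}, it follows that $m(\be_c,h)/h\to\infty$.
\end{ex}

\begin{ex}\label{ex4}
Let $d\ge5$ and let $(\be,h)$ be near-critical with $\be>\be_c$. By (\ref{M1}) below, $\ka\ge ch\xi$. Inequality (\ref{mm}) with $\be'=\be_c-\xi^{-2}$, together with (\ref{nu}) and Theorem \ref{low}, gives
\[
c\,h\,\xi^2\le m(\be,h)\le C/\xi.
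\]
The two sides are of different order if $h\ll(\be-\be_c)^{3/2}$. In particular, we do not determine the exponent of the mass on the coexistence line.
\end{ex}

The square-root heuristic behind our approach comes from the work of Kosygina, Mountford and Zerner \cite{KMZ11}. They show that the Lyapunov exponents of simple random walk in a small i.i.d.\ potential $\ga V$ are asymptotic to a multiple of $\sqrt\ga$. Their lower bound has two steps. First, the annealed weight of a path, which is a non-linear function of its local times, is replaced by the effect of a constant potential. Second, the square root arises because the walk needs time of order $1/\ga$ to cross a slab of width $\ga^{-1/2}$.

We take two loosely analogous steps for a self-interacting walk attached to the Ising model, with $\ka$ as the constant potential. The slab crossings of this walk are not independent, and we have no invariance principle for it. Both steps are therefore carried out with Griffiths' inequalities.

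Section \ref{tools} contains these two steps. Theorems \ref{comp} and \ref{upp} are proved in Section \ref{upper}, and Theorem \ref{low} in Section \ref{lower}. Each of these two sections ends with one half of Theorem \ref{iso} for $d=4$. The appendix deals with Propositions \ref{std} and \ref{known}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two main tools}\label{tools}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We use the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS82} and derive the little of it that we need. Throughout this section $\La\ni0$ is finite, and the field $h_x\ge0$ may depend on $x\in\La$.

Let $\mu_0$ be the uniform distribution on $\{-1,1\}$, and for $j\ge1$ define on $[-1,1]$ the measure
\[
\mu_j(d\ph):=\frac{(1-\ph^2)^{j-1}}{2^j\,(j-1)!}\,d\ph.
\]
For smooth $f$ and all $j\ge0$,
\begin{equation}\label{ibp}
\int\ph f(\ph)\,\mu_j(d\ph)=\int f'(\ph)\,\mu_{j+1}(d\ph).
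\end{equation}
This is the fundamental theorem of calculus if $j=0$ and an integration by parts if $j\ge1$. For $\ell\in\N_0^\La$ set
\[
Z_\ell:=\int\exp\Big(\be\sum_{xy}\ph_x\ph_y+\sum_xh_x\ph_x\Big)\prod_{x\in\La}\mu_{\ell(x)}(d\ph_x),
\]
and let $\av{\cdot}_\ell$ be the corresponding normalized expectation. For $\ell=0$ this is the Ising expectation $\av{\cdot}_\La$.

Given the moduli $|\ph_x|\le1$, the signs form an Ising model with couplings $\be|\ph_x\ph_y|\le\be$ and fields $h_x|\ph_x|\le h_x$. Hence Griffiths' inequalities give
\begin{equation}\label{gks}
0\le\av{\ph_x}_\ell\le\av{\si_x}_\La\qquad\mbox{and}\qquad0\le\av{\ph_x\ph_y}_\ell\le\av{\si_x\si_y}_\La.
\end{equation}
Differentiating $\ln(Z_\ell/Z_0)$ and applying (\ref{gks}) shows that
\begin{equation}\label{mono}
Z_\ell/Z_0\mbox{ is non-increasing in $\be$ and in each $h_x$.}
\end{equation}

A \emph{path} is a nearest-neighbor sequence $\pi=(\pi_0,\ldots,\pi_k)$ in $\La$ with $\pi_0=0$. Its length is $|\pi|:=k\ge0$, and we write $\pi:0\to x$ if $\pi_k=x$. Its local times and its weight are
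\[
\ell_\pi(x):=\#\{0\le i\le k\mid\pi_i=x\}\qquad\mbox{and}\qquad\rho(\pi):=\be^{|\pi|}\,Z_{\ell_\pi}/Z_0.
\]

The first tool says that the field acts on these weights at least like a constant potential of size $\ka$. Bounds of the type (\ref{GK}) go back, in the language of random currents, to \cite{AF86}; see also \cite{FFS92}. The idea of obtaining exponential decay from the chance that a path ends at each step appears in \cite{LT21}, for spin $O(N)$ models with $N\ge2$. For us it is essential that this chance is of order $h/M$ and not only of order $h$.

\begin{lemma}\label{kill}
Let $h_x=h>0$ for all $x$. Then for all $x\in\La$ and $k\in\N_0$,
\begin{eqnarray}
\label{GK}\av{\si_0\si_x}_\La-\av{\si_0}_\La\av{\si_x}_\La&\le&\sum_{\pi:0\to x}\rho(\pi),\\
\label{tail}\sum_{\pi:\,|\pi|\ge k}\rho(\pi)&\le&\frac{M(\be,h)}{h}\,e^{-\ka k}.
\end{eqnarray}
\end{lemma}

\begin{proof}
At first let the fields $h_x>0$ be arbitrary. Write $\mathbf 1_x$ for the indicator function of $\{x\}$, and $y\sim x$ if $y\in\La$ is a neighbor of $x$. By (\ref{ibp}),
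\begin{equation}\label{one}
Z_\ell\av{\ph_x}_\ell=Z_{\ell+\mathbf 1_x}\Big(h_x+\be\sum_{y\sim x}\av{\ph_y}_{\ell+\mathbf 1_x}\Big).
\end{equation}
For $\pi:0\to x$ set
\[
D(\pi):=h_x+\be\sum_{y\sim x}\av{\ph_y}_{\ell_\pi}.
\]
Define a random walk $S$, started at $0$ and with law $P$, as follows. If its trajectory so far is $\pi:0\to x$, then it is killed with probability $h_x/D(\pi)$ and steps to $y\sim x$ with probability $\be\av{\ph_y}_{\ell_\pi}/D(\pi)$. We claim that
\begin{equation}\label{start}
P[S\mbox{ begins with }\pi]=\frac{\rho(\pi)D(\pi)}{\av{\si_0}_\La}.
\end{equation}
For $|\pi|=0$ this is (\ref{one}) with $\ell=0$ and $x=0$. If $\pi'$ extends $\pi$ by a step to $y$, then (\ref{one}) gives $\rho(\pi)\be\av{\ph_y}_{\ell_\pi}=\rho(\pi')D(\pi')$. Thus (\ref{start}) follows by induction.

The killing probabilities are bounded away from $0$, so the total number $\zeta$ of steps is $P$-a.s.\ finite. By (\ref{start}), the complete trajectory equals a given $\pi:0\to x$ with probability $h_x\rho(\pi)/\av{\si_0}_\La$. Consequently,
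\begin{equation}\label{ward}
\av{\si_0}_\La=\sum_{y\in\La}h_y\sum_{\pi:0\to y}\rho(\pi).
\end{equation}
Now increase a single field $h_x$ by $\eps>0$. By (\ref{mono}) none of the weights $\rho(\pi)$ increases. Hence (\ref{ward}) shows that $\av{\si_0}_\La$ grows by at most $\eps\sum_{\pi:0\to x}\rho(\pi)$. The left hand side of (\ref{GK}) is $\partial\av{\si_0}_\La/\partial h_x$, so (\ref{GK}) follows.

Finally let $h_x=h$ for all $x$. By (\ref{gks}) and monotonicity in the volume, $\av{\ph_y}_\ell\le M(\be,h)$ for all $y$ and $\ell$. Whatever its past, the walk therefore makes another step with probability at most
\[
\frac{2d\be M(\be,h)}{h+2d\be M(\be,h)}=e^{-\ka}.
\]
It follows that
\[
\sum_{\pi:\,|\pi|\ge k}\rho(\pi)=\frac{\av{\si_0}_\La}{h}\,P[\zeta\ge k]\le\frac{M(\be,h)}{h}\,e^{-\ka k}.\qedhere
\]
\end{proof}

The second tool bounds the weight of paths which travel far in few steps. Its role resembles that of Donsker's theorem in \cite{KMZ11}. The monotonicity of path weights on which it rests is classical; see \cite{FFS92}.

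\begin{lemma}\label{speed}
Let $0<\be'\le\be$ and $N\ge0$. Then for all $x\in\La$,
\[
\sum_{\pi:0\to x,\ |\pi|\le N}\rho(\pi)\le\Big(\frac{\be}{\be'}\Big)^N\av{\si_0\si_x}_{\be',0}.
\]
\end{lemma}

\begin{proof}
A prime marks quantities computed at inverse temperature $\be'$ and in zero field. By (\ref{mono}),
\begin{equation}\label{heat}
\rho(\pi)\le(\be/\be')^{|\pi|}\rho'(\pi).
\end{equation}
By (\ref{ibp}), for all $z\in\La$,
\[
Z'_\ell\av{\ph_z\ph_x}'_\ell=Z'_{\ell+\mathbf 1_z}\Big(\mathbf 1_x(z)+\be'\sum_{y\sim z}\av{\ph_y\ph_x}'_{\ell+\mathbf 1_z}\Big).
\]
We start from $\ell=0$ and $z=0$ and iterate this identity. With $k:=\lfloor N\rfloor$ the result is
\[
\av{\si_0\si_x}'_\La=\sum_{\pi:0\to x,\ |\pi|\le k}\rho'(\pi)+\be'\sum_{\pi:\,|\pi|=k}\rho'(\pi)\sum_{y\sim\pi_k}\av{\ph_y\ph_x}'_{\ell_\pi}.
\]
The last term is non-negative by (\ref{gks}), and the left hand side is at most $\av{\si_0\si_x}_{\be',0}$. Together with (\ref{heat}) this proves the lemma.
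\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the upper bound}\label{upper}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{proof}[Proof of Theorem \ref{comp}]
It suffices to prove (\ref{split}) for finite $U$. Take $\La\supset U$ and sum (\ref{GK}) over $x\in U$. Bound the contribution of the paths with $|\pi|\le N$ by Lemma \ref{speed}, and that of the other paths by (\ref{tail}). Since $\av{\si_0\si_x}_{\be',0}=G_{\be',0}(x)$, letting $\La\nearrow\Z^d$ gives (\ref{split}).

For (\ref{mm}) choose
\[
U=\{ne_1\}\qquad\mbox{and}\qquad N=\frac{n\,m(\be',0)}{\ka+\ln(\be/\be')}.
\]
By Proposition \ref{std}(b) the first term on the right of (\ref{split}) is then at most $e^{-\ka N}$. Hence $G_{\be,h}(ne_1)\le(1+M(\be,h)/h)\,e^{-\ka N}$, which implies (\ref{mm}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{upp}]
We take $\xi$ so large that $\xi\ge2$ and $\xi^{-2}\le\be_c/2$. Note that $h\le\xi^{-3}$ and $|\be-\be_c|\le\xi^{-2}$.

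We first determine the size of the potential. Without any further restriction on $\be$,
\begin{equation}\label{M1}
M(\be,h)\le C/\xi.
\end{equation}
For $\be\le\be_c$ this follows from (\ref{delta}) by monotonicity. For $\be>\be_c$ we apply (\ref{extra}) with $\be'=\be_c$ and then the upper bound in (\ref{delta}), which holds for all $h>0$ because $M\le1$. This yields
\[
M(\be,h)^3\le C\big(\xi^{-3}+\xi^{-2}M(\be,h)\big),
\]
and (\ref{M1}) follows.

Next we claim that if $\be\le\be_c+Kh^{2/3}$ then
\begin{equation}\label{M2}
M(\be,h)/h\le C\xi^2\qquad\mbox{and therefore}\qquad\ka\ge c\,\xi^{-2}.
\end{equation}
If $|\be-\be_c|\le Kh^{2/3}$ then $h\ge c\xi^{-3}$, and (\ref{M2}) follows from (\ref{M1}). Otherwise $\be_c-\be\ge\xi^{-2}/2$. In that case concavity, (\ref{ir}) and (\ref{nu}) give
\[
M(\be,h)/h\le\chi(\be,0)\le C\big(1+m(\be,0)^{-2}\big)\le C\xi^2.
\]

Now set $\be':=\be_c-\xi^{-2}$. Then $\be_c/2\le\be'\le\be$ and $\ln(\be/\be')\le C_1\xi^{-2}$, where $C_1:=4/\be_c$. By (\ref{ir}) and (\ref{nu}) there is $c_1=c_1(d)>0$ such that for all $n\ge1$,
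\[
\sum_{|x|\ge n}G_{\be',0}(x)\le C\sum_{j\ge n}j\,e^{-cj/\xi}\le C\xi^2e^{-c_1n/\xi}.
\]
To reach distance $n$ the walk has to cross $n/\xi$ slabs of width $\xi$. We allot $\eps\xi^2$ steps to each slab, where $\eps:=c_1/(2C_1)$. That is, we use (\ref{split}) with $N=\eps n\xi$. In view of (\ref{M2}) we obtain
\begin{equation}\label{far}
\sum_{|x|\ge n}G_{\be,h}(x)\le C\xi^2\Big(e^{(C_1\eps-c_1)n/\xi}+e^{-c\eps n/\xi}\Big)\le C\xi^2e^{-cn/\xi}.
\end{equation}

It remains to make this bound pointwise. For $|x|\le\xi$ the theorem follows from (\ref{ir}). Let $n:=|x|>\xi$. There are at least $cn^d$ sites $y$ with $|y|\ge n/2$ and $\|y\|_1\le n$. By Proposition \ref{std}(b), each of them satisfies $G_{\be,h}(y)\ge G_{\be,h}(ne_1)\ge G_{\be,h}(x)$. Thus (\ref{far}) implies
\[
G_{\be,h}(x)\le Cn^{-d}\xi^2e^{-cn/\xi}\le Cn^{2-d}e^{-cn/\xi}.\qedhere
\]
\end{proof}

Finally let $d=4$. By Proposition \ref{known}, $\ka(\be_c,h)=h^{2/3+o(1)}$. Inequality (\ref{half}) and the same proposition give
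\begin{equation}\label{four}
m(\be_c,h)\ge\ka^{1/2+o(1)}=h^{1/3+o(1)}.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the lower bound}\label{lower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{proof}[Proof of Theorem \ref{low}]
We begin by showing that for all near-critical $(\be,h)$,
\begin{equation}\label{chi}
\chi(\be,h)\ge c\,\xi^2.
\end{equation}
Let $A\ge1$, assume $\xi^3\ge A$, and set $a:=A\xi^{-3}$. There is $C_2=C_2(d)\ge1$ such that
\begin{equation}\label{big}
M(\be,C_2a)\ge M(\be_c,a)\ge cA^{1/3}/\xi.
\end{equation}
The second inequality is (\ref{delta}). The first one holds for $\be\ge\be_c$ by monotonicity. For $\be<\be_c$ it follows from (\ref{extra}), applied to the pair $\be\le\be_c$, because
\[
2d(\be_c-\be)M(\be_c,a)\le CA^{1/3}\xi^{-3}\le Ca.
\]
By (\ref{big}) and (\ref{M1}) we can fix $A=A(d)$ such that $M(\be,C_2a)\ge M(\be,h)+1/\xi$. Then $C_2a>h$, and by concavity
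\[
\chi(\be,h)\ge\frac{M(\be,C_2a)-M(\be,h)}{C_2a-h}\ge\frac{\xi^2}{C_2A}.
\]
This proves (\ref{chi}).

Next we treat distances below the correlation length. For this we raise the field until the correlation length matches the distance. Let $r_0=r_0(d)$ be large. For $r_0\le r\le\xi$ set $h_r:=r^{-3}$. Then
\[
h\le h_r,\qquad|\be-\be_c|\le h_r^{2/3},\qquad r/\sqrt2\le\xi(\be,h_r)\le r.
\]
Thus (\ref{chi}) and Theorem \ref{upp}, with $K=1$, apply to $(\be,h_r)$. The former gives $\chi(\be,h_r)\ge cr^2$. The latter gives for $0<\eps<1$,
\[
\sum_{|x|<\eps r}G_{\be,h_r}(x)+\sum_{|x|>r/\eps}G_{\be,h_r}(x)\le1+C\big(\eps^2+e^{-c/\eps}\big)r^2.
\]
We can therefore fix $\eps=\eps(d)$ and $r_0$ such that
\[
\sum_{\eps r\le|x|\le r/\eps}G_{\be,h_r}(x)\ge c\,r^2.
\]
This sum has at most $Cr^d$ terms. If $n\le\eps r$ then each of them is at most $G_{\be,h_r}(ne_1)$ by Proposition \ref{std}(b), and hence at most $G_{\be,h}(ne_1)$ by Proposition \ref{std}(a). So $G_{\be,h}(ne_1)\ge cr^{2-d}$. The choice $r=\max\{r_0,n/\eps\}$ yields
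\begin{equation}\label{near}
G_{\be,h}(ne_1)\ge c\,n^{2-d}\qquad\mbox{for }1\le n\le\eps\xi.
\end{equation}

Larger distances are handled by log-convexity. We may assume that $k:=\lfloor\eps\xi/2\rfloor\ge1$. By (\ref{near}) and (\ref{ir}),
\[
G_{\be,h}(2ke_1)\ge e^{-C}G_{\be,h}(ke_1).
\]
The ratios $G_{\be,h}((j+1)e_1)/G_{\be,h}(je_1)$ are non-decreasing in $j$, so they are at least $e^{-C/k}$ for all $j\ge2k$. Hence for $n\ge2k$,
\[
G_{\be,h}(ne_1)\ge G_{\be,h}(2ke_1)\,e^{-Cn/k}\ge c\,n^{2-d}e^{-Cn/\xi}.
\]
Together with (\ref{near}) this proves the theorem on the axis. The first inequality in (\ref{mms}) extends it to all $x\ne0$.
\end{proof}

It remains to prove the counterpart of (\ref{four}). Let $d=4$ and $0<\eps<1$. By Proposition \ref{known} and concavity, as $h\searrow0$,
\[
\chi(\be_c,h)\ge\frac{M(\be_c,h^{1-\eps})-M(\be_c,h)}{h^{1-\eps}}=h^{-2(1-\eps)/3+o(1)}.
\]
On the other hand, summing (\ref{ir}) gives $\chi(\be_c,h)\le C(1+m(\be_c,h)^{-2})$. Therefore $m(\be_c,h)\le h^{(1-\eps)/3+o(1)}$. Since $\eps$ is arbitrary, this completes the proof of Theorem \ref{iso}.

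%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{proof}[Proof of Proposition \ref{std}]
Under the stated assumption the Gibbs measure is unique, so it is also the limit of the measures on tori.

(a) Apart from (\ref{extra}), these are the usual consequences of Griffiths' inequalities and the GHS inequality \cite{GHS70}; see \cite{FFS92}. Inequality (\ref{extra}) is a form of the extrapolation principle used in \cite{AF86}. To prove it, let $h>0$ and let $\tilde M$ be the magnetization on a torus. By the GHS inequality,
\[
{\rm Cov}(\si_0,\si_x\si_y)\le\tilde M\,\big({\rm Cov}(\si_0,\si_x)+{\rm Cov}(\si_0,\si_y)\big).
\]
Summing over the edges gives $\partial_\be\tilde M\le2d\tilde M\,\partial_h\tilde M$. Fix $b>M(\be,h)$ and take the torus so large that $b>\tilde M(\be,h)$. The function $u\mapsto\tilde M(\be-u,h+2dbu)$ has derivative at least $2d(b-\tilde M)\,\partial_h\tilde M$, which is non-negative wherever $\tilde M\le b$. Hence this function never falls below its value at $u=0$. Set $u=\be-\be'$, let the torus grow, and then let $b\searrow M(\be,h)$.

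(b) Monotonicity along the axis and (\ref{mms}) are the inequalities of \cite{MM77,He77} for $\av{\si_0\si_x}_{\be,h}$. They are not affected by subtracting the constant $M(\be,h)^2$. Log-convexity follows from reflection positivity through sites and through bonds, applied to the variables $\si_{ne_1}-M(\be,h)$; see \cite{FFS92}.

(c) By the infrared bound \cite{FSS76}, which allows a uniform field, the Fourier transform of $G_{\be,h}$ is at most $C/(\be\|p\|_2^2)$ on $[-\pi,\pi]^d$. For $d\ge3$ this implies
\[
\sum_{|x|,|y|\le n}G_{\be,h}(x-y)\le C\be^{-1}(n+1)^{d+2}.
\]
By (b) each term is at least $G_{\be,h}(2dne_1)$. Therefore $G_{\be,h}(ne_1)\le C\be^{-1}(n+1)^{2-d}$ for all $n\ge0$. By log-convexity,
\[
G_{\be,h}(ne_1)\le G_{\be,h}(\lfloor n/2\rfloor e_1)\,e^{-m(\be,h)n/2}.
\]
Now (\ref{ir}) follows from (\ref{mms}).
\end{proof}

\begin{proof}[Sources for Proposition \ref{known}]
The lower bound in (\ref{delta}) holds for all $d\ge2$ by \cite{ABF87}. The upper bound is proved in \cite{AF86}, with a logarithmic correction if $d=4$. That $\nu=1/2$ for $d\ge4$ is proved in \cite{DP25}.

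The form (\ref{nu}) is obtained as follows. The sharp length $L(\be)$ used in \cite{DP25} satisfies $m(\be,0)\ge c/L(\be)$ by the Simon--Lieb inequality. For $d\ge5$ it is shown in \cite{DP25} that $G_{\be,0}(x)\ge c|x|^{2-d}$ whenever $1\le|x|\le cL(\be)$. Hence $L(\be)^2\le C\chi(\be,0)$. Finally, $\chi(\be,0)\le C/(\be_c-\be)$ for $d\ge5$ by \cite{Ai82}.
\end{proof}

\end{document}
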